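\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BT}{\mathbb{T}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\diag}{\mathrm{diag}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Nm}{\mathrm{N}}\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rank}{\mathrm{rank}\,}\newcommand{\wh}{\widehat}
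\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Heegner points and Gross points over the cyclotomic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\BQ$ be a semistable elliptic curve, $K$ an imaginary quadratic field, and $p$ an odd ordinary prime which does not divide the algebraic part of $L(1,E/K)$. Under mild conditions on $E[p]$, we determine the analytic and algebraic ranks of the twists of $E$ by all ring class characters of $p$-power order of all layers of the cyclotomic $\BZ_p$-extension of $K$. The characters may ramify at $p$, at a set of primes of positive density, and at one inert multiplicative prime. It follows that the rank part of the BSD conjecture and the finiteness of $\Sha$ hold over every number field inside a non-abelian extension of $\BQ$ of infinite dimension, in which the rank can be unbounded.
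\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

Let $E$ be a semistable elliptic curve over $\BQ$ with conductor $N$, minimal discriminant $\Delta_E$, N\'eron differential $\omega_E$ and newform $\phi=\sum a_nq^n$. Let $K$ be an imaginary quadratic field whose discriminant $D$ is prime to $N$. For an odd prime $p$, let $F_n$ be the layer of degree $p^n$ of the cyclotomic $\BZ_p$-extension of $\BQ$, and put $K_n=KF_n$. A ring class character $\chi$ of $K_n$ is a Hecke character of finite order which is trivial on the ideles of $F_n$. Write $H_\chi/K_n$ for the extension it cuts out, and $L(s,E,\chi)$ for the twist of $L(s,E/K_n)$ by $\chi$. Assume the following condition $(*)$:
\begin{enumerate}
\item[(i)] $p\nmid N$, the map $G_\BQ\to\GL(E[p])$ is surjective, and $p\nmid\ord_\ell\Delta_E$ for all $\ell\mid N$;
\item[(ii)] either $a_p\not\equiv0,\pm1\pmod p$, or else $a_p\equiv-1\pmod p$, $p\mid D$ and $E[p]$ is not semisimple as a $G_{\BQ_p}$-module;
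\item[(iii)] the rational number $\sqrt{|D|}\,L(1,E/K)\big/\int_{E(\BC)}|\omega_E\wedge\overline\omega_E|$ is a $p$-adic unit.
\end{enumerate}
If $L(1,E/K)\ne0$, then $(*)$ holds for a set of primes $p$ of density one, by theorems of Serre.

Cai, Chen and Liu \cite{CCL} prove the rank part of the BSD conjecture for families of quadratic twists of $X_0(36)$. They control the $2$-divisibility of Gross and Heegner points by norm relations, and then apply the Waldspurger and Gross--Zagier formulae \cite{CST}. Over $\BQ$, the conjecture in Selmer corank at most one and Goldfeld's conjecture have since been announced in general \cite{OA1,OA2}. We do not use these results.

For twists by Artin representations of large dimension the difficulty is of another kind. The points live on Shimura curves over totally real fields of growing degree, and no norm relation connects the different curves. The theorems of Cornut and Vatsal \cite{CV} concern a fixed CM field and large conductor. For Kummer towers, root numbers and Selmer coranks are computed in \cite{Do,CFKS}. Darmon and Tian \cite{DT} proposed to explain the predicted growth by Heegner points on a varying collection of Shimura curves, and this requires one to show that such points are nontrivial.

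Let $S$ be the set of primes $\ell\nmid pND$ such that $E$ has no point of order $p$ over the residue fields of $K$ above $\ell$. It has positive density. Call a ring class character $\chi$ of $K_n$ \emph{admissible} if its order is a power of $p$, and if, apart from primes above $S\cup\{p\}$, it ramifies above at most one prime of $F_n$, which divides $N$ and is inert in $K_n$. Put $r(\chi)=1$ if there is such a prime, and $r(\chi)=0$ otherwise.

\begin{thm}\label{th:chi}
Assume $(*)$. For every $n\ge0$ and every admissible character $\chi$ of $K_n$,
\begin{enumerate}
\item $\ord_{s=1}L(s,E,\chi)=r(\chi)=\dim\,(E(H_\chi)\otimes\BC)^\chi$;
\item $\Sha(E/H_\chi)$ is finite.
\end{enumerate}
If $r(\chi)=1$, the space in (1) is spanned by a Heegner point on a Shimura curve over $F_n$.
\end{thm}

Let $q$ be either $1$ or a prime factor of $N$ which is inert in every $K_n$. Let $\Omega$ be the compositum of the $H_\chi$, over all $n$ and all admissible $\chi$ unramified above $N/q$. For each $n$ it contains a $\BZ_p^{p^n}$-extension of $K_n$. So $\Gal(\Omega/\BQ)$ has non-abelian $p$-adic Lie quotients of arbitrarily large dimension.

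\begin{thm}\label{th:field}
Assume $(*)$. For every number field $H\subset\Omega$,
\begin{enumerate}
\item $\ord_{s=1}L(s,E/H)=\rank E(H)$;
\item $\Sha(E/H)$ is finite.
\end{enumerate}
If $H/K_n$ is abelian, its characters are admissible, and $e_q$ is its ramification index above $q$ (with $e_1=1$), then the rank is $[H:K_n](1-1/e_q)$. The rank is unbounded in $\Omega$ when $p\mid q+1$.
\end{thm}

For $p=3$ and $K=\BQ(\sqrt{-3})$ these fields are given by radicals.

\begin{thm}\label{th:eleven}
Condition $(*)$ holds for $E=X_0(11)$, $K=\BQ(\sqrt{-3})$ and $p=3$. One may take $q=11$, and $S=\{2,5,7,13,17,19,23,\dots\}$. The field $\Omega$ contains all $3$-power roots of all real elements of $\BQ(\mu_{3^\infty})$ which are units outside $S\cup\{3,11\}$. In particular, if $\ell_1,\dots,\ell_k\in S\cup\{3\}$ are distinct, then the algebraic and analytic ranks of $E$ over
$$\BQ\big(\mu_{3^n},\,11^{1/3^n},\,\ell_1^{1/3^n},\dots,\ell_k^{1/3^n}\big)$$
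are both equal to $3^{nk}(3^n-1)$, and $\Sha$ is finite over this field.
\end{thm}

The main ingredient is a substitute for the missing norm relation between $F_n$ and $\BQ$. Let $f_{F_n}$ be the primitive integral eigenform of $E/F_n$ on a definite quaternion algebra. We show that its $p$-stabilization, restricted to the Shimura set over $\BQ$, is modulo $p$ a \emph{nonzero} multiple of the $p$-stabilization of $f_\BQ$ (Theorem \ref{th:bc}). Hence the sum of $f_{F_n}$ over the Gross points of $K_n$ is a $p$-adic unit for all $n$.

Counting fixed points of $\Gal(F_n/\BQ)$, as in the work of Treumann and Venkatesh \cite{TV}, compares the Hecke modules over $F_n$ and $\BQ$. By itself it cannot tell $f_{F_n}$ from the forms congruent to it; compare the problem of integral period relations for base change \cite{TU}. We overcome this by writing the socle of the Hecke algebra over $F_n$ as a determinant, whose Galois-fixed terms give the socle over $\BQ$. Here we use Taylor--Wiles primes and a theorem of Brochard \cite{Br}. The passage from Gross points to Heegner points through the reduction at a multiplicative prime follows an idea of Bertolini and Darmon \cite{BD}.

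The method has limits. It says nothing about zeros of order at least two or about the BSD leading term, and it needs (iii). For $p\ge5$ it does not cover the Kummer towers of \cite{DT}, whose base field is $\BQ(\mu_p)$.

\section{\bf The Shimura Set and Gross Points}

We assume $(*)$ from now on. In this section $L$ is one of the fields $F_n$. Let $\fp$ be its prime above $p$, $\pi$ a uniformizer at $\fp$, and $\BA_L$ its ring of finite adeles. Write $a_w$ for the Hecke eigenvalues of $E/L$. Note that $a_\fp=a_p$.

The commutator subgroup of $\GL_2(\BF_p)$ is $\SL_2(\BF_p)$, which has index prime to $p$. So $L$ is linearly disjoint from $K(E[p])$. Moreover, by the Chebotarev theorem, any finite abelian extension of $L$ has infinitely many split primes $w$ whose Frobenius acts on $E[p]$ as $-1$. For these primes
\begin{equation}\label{eq:noneis}
a_w-\Nm w-1\equiv-4\not\equiv0\pmod p.
\end{equation}

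\subsection{The Shimura Set}
Write $N=N^+N^-$, where $N^-$ is the product of the prime factors inert in $K$. Since $L(1,E/K)\neq0$, their number is odd. Let $B$ be the definite quaternion algebra of discriminant $N^-$, and embed $K$ in $B$. Let $G$ be the algebraic group $B^\times/\BQ^\times$ and $T\subset G$ the torus $K^\times/\BQ^\times$.

Let $\CR\subset B$ be an Eichler order of level $N^+$ with $\CO_K\subset\CR_\ell$ for all $\ell\ne p$. For $\ell\nmid N$ identify $\CR_\ell$ with $M_2(\BZ_\ell)$. Let $v_0$ be the standard vertex of the tree of $\PGL_2(\BQ_p)$, and $v'=\diag(p^{-1},1)v_0$. We choose $\CR_p$ and its identification so that
\begin{itemize}
\item $T$ is the diagonal torus at $p$, if $p$ splits in $K$;
\item $T(\BQ_p)$ fixes $v'$, if $p$ is inert;
\item $T(\BQ_p)$ preserves the edge $\{v_0,v'\}$, if $p$ ramifies.
\end{itemize}
In the tree of $\PGL_2(L_\fp)$ put $d=\diag(\pi,1)$ and $v_i=d^iv_0$. The edge from $v_0$ to $v'$ becomes the path $v_0,v_{-1},\dots,v_{-e}$, where $e=[L:\BQ]$.

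For an open compact subgroup $U$ of $G(\BA_L)$ put $X(U)=G(L)\backslash G(\BA_L)/U$. Let $U_L^0$ be the image of $(\wh\CR\otimes\CO_L)^\times$. As $e$ is odd and $L$ is unramified at $N$, the order $\CR\otimes\CO_L$ is an Eichler order of level $N^+$ in the totally definite algebra of discriminant $N^-\CO_L$. By cyclic base change, the Jacquet--Langlands correspondence and multiplicity one, there is a Hecke eigenfunction
$$f_L:X(U_L^0)\longrightarrow\BZ$$
with eigenvalues $a_w$ and coprime values, and it is unique up to sign. It is invariant under $\Gal(L/\BQ)$, because this group has odd order.

\begin{lem}\label{lem:ihara}
The functions $f_L(x)$ and $f_L(xd^{-1})$ are linearly independent modulo $p$.
\end{lem}
\begin{proof}
Otherwise $f_L\bmod p$ is invariant under the stabilizers of two adjacent vertices, hence under $\SL_2(L_\fp)$. By strong approximation it factors through the reduced norm. Then $a_w\equiv\Nm w+1$ for almost all $w$ split in some abelian extension of $L$. This contradicts \eqref{eq:noneis}.
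\end{proof}

Put $\alpha=a_p\bmod p$. For $0\le c<e$ define
$$\theta_{L,c}(x)=f_L(xd^{-c})-\alpha^{-1}f_L(xd^{-c-1})\in\BF_p,\qquad \theta_\BQ=\theta_{\BQ,0}.$$
This function is nonzero and Galois invariant. It is right invariant under the Iwahori subgroup fixing $v_{-c}$ and $v_{-c-1}$. The double coset of $\diag(a,1)$, for $0\ne a\in\CO_\fp$, acts on it by $\alpha^{\ord_\fp a}$.

\subsection{Euler System}
Let $\fc=\fp^j\fc'$, where $\fc'$ is a squarefree ideal of $\CO_L$ prime to $pND$. Let $V_\fc\subset T(\BA_L)$ be the image of $(\wh\CO_L+\fc\wh\CO_{KL})^\times$. Then $C_\fc=T(L)\backslash T(\BA_L)/V_\fc$ is the Galois group of a ring class field $H_\fc/KL$.

A \emph{Gross point} of conductor $\fc$ is an element $x_\fc\in G(\BA_L)$, trivial outside $\fp\fc$, such that $T(\BA_L)\cap x_\fc U_L^0x_\fc^{-1}=V_\fc$. Put
$$P_L(\fc)=\frac1{\#(T(L)\cap V_\fc)}\sum_{t\in C_\fc}f_L(tx_\fc).$$
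This is the integral of $f_L(tx_\fc)$ over $T(L)\backslash T(\BA_L)$ for the measure which gives $V_\fc$ volume $1$. It does not depend on $x_\fc$, since $T(L_w)$ is transitive on the vertices of a given conductor. Let $\eta_w=1,-1,0$ according as $w$ is split, inert or ramified in $KL$.

\begin{lem}\label{lem:euler}
\begin{enumerate}
\item If $w\nmid\fc$, and either $w=\fp$ or $w\nmid ND$, then $P_L(\fc w)=(a_w-1-\eta_w)P_L(\fc)$.
\item For $j\ge2$ we have $P_L(\fp^j\fc')=u_jP_L(\fc')$, where $u_j$ is an integer prime to $p$.
\end{enumerate}
\end{lem}
\begin{proof}
A vertex of conductor $1$ at $w$ has $1+\eta_w$ neighbours of conductor $1$. Its other neighbours have conductor $w$ and are permuted simply transitively by $V_\fc/V_{\fc w}$. Integrating the Hecke relation gives (1).

A vertex of conductor $\fp^j$, $j\ge1$, has one neighbour of conductor $\fp^{j-1}$ and $p$ neighbours of conductor $\fp^{j+1}$. So $P_j=P_L(\fp^j\fc')$ satisfies $P_2=a_pP_1-(p-\eta_\fp)P_0$, and $P_{j+1}=a_pP_j-pP_{j-1}$ for $j\ge2$. Thus $u_j\equiv a_p^{j-2}(a_p-1)(a_p-\eta_\fp)$, which is nonzero modulo $p$ by (ii).
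\end{proof}

\subsection{Waldspurger Formula}

\begin{thm}[\cite{Wa}, \cite{Ne2}]\label{th:wald}
Let $\chi$ be a character of $C_\fc$ with $\sum_{t\in C_\fc}f_L(tx_\fc)\chi(t)\ne0$. Then $L(1,E,\chi)\ne0$. Consequently, as $E$ has no complex multiplication, the $\chi$-parts of $E(H_\chi)$ and $\Sha(E/H_\chi)$ are finite.
\end{thm}

\begin{lem}\label{lem:base}
Given (i), condition (iii) holds if and only if $P_\BQ(1)$ is a $p$-adic unit.
\end{lem}
\begin{proof}
The explicit formula of \cite{CST} reads
$$\sqrt{|D|}\,L(1,E/K)=8\pi^2(\phi,\phi)_{\Gamma_0(N)}\frac{P_\BQ(1)^2}{\langle f_\BQ,f_\BQ\rangle},\qquad \langle f_\BQ,f_\BQ\rangle=\sum_x\frac{f_\BQ(x)^2}{w(x)},$$
where $w(x)$ is the order of the stabilizer of $x$, a divisor of $12$. We may assume that $E$ is optimal, since it has no $p$-isogeny. Its Manin constant is prime to $p$ \cite{Ma}. So up to a $p$-adic unit, $8\pi^2(\phi,\phi)$ is the modular degree times $\int|\omega_E\wedge\overline\omega_E|$.

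The divisor $\sum f_\BQ(x)w(x)^{-1}[x]$ is $p$-integral. This needs proof only if $p=3$ and $3\mid w(x)$. Choose a prime $r\nmid N$ with $r\equiv2\pmod 3$ and $3\nmid a_r$. An element of order $3$ of the stabilizer permutes the $r+1$ neighbours of $x$ at $r$ freely, so $3\mid a_rf_\BQ(x)$, as required.

This divisor is therefore a $p$-primitive eigenvector, and its norm for the monodromy pairing is $\langle f_\BQ,f_\BQ\rangle$. By \cite{RT,Tak}, the quotient of the norm of a primitive eigenvector by the modular degree involves only primes dividing $\prod_{\ell\mid N}\ord_\ell\Delta_E$. The lemma follows.
\end{proof}

\section{\bf Base Change of Gross Points}

Fix $F=F_n$. Put $\Gamma=\Gal(F/\BQ)$ and $e=p^n$.

\begin{thm}\label{th:bc}
For each $0\le c<e$ there is $\kappa_c\in\BF_p^\times$ such that $\theta_{F,c}(x)=\kappa_c\,\theta_\BQ(x)$ for all $x\in G(\BA_\BQ)$.
\end{thm}

Until the end of its proof we fix $c$, write $\theta_F=\theta_{F,c}$, and let $L$ stand for $\BQ$ or $F$.

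\subsection{Deformation Rings}
Let $\ad$ be the module of trace zero endomorphisms of $E[p]$. Let $\lambda$ be the unramified quotient of $E[p]$ at $p$, and $\fn\subset\fb\subset\ad$ the corresponding filtration. The character $\ad/\fb$ is ramified, and $(\ad/\fn)(1)\simeq E[p]\otimes\lambda$. By (ii), neither has $G_{\BQ_p}$-invariants. Since $\Gamma$ is a $p$-group,
\begin{equation}\label{eq:h0}
H^0(L_\fp,\ad/\fb)=H^0(L_\fp,(\ad/\fn)(1))=0.
\end{equation}

Consider finite sets $\CQ=\CQ_1\cup\{r_0\}$ of primes $r\nmid pN$ with the following properties. Each $r\in\CQ$ splits completely in $F$, and its Frobenius has distinct eigenvalues on $E[p]$. The primes in $\CQ_1$ are $\equiv1\pmod p$, while $r_0\equiv-1\pmod p$ and $p\nmid a_{r_0}$. A prime $r_0$ exists by (i). Choose an eigenvalue $\alpha_r$ for each $r$, and let $k=\BF_p(\alpha_r:r\in\CQ)$. In all cases $\alpha_r^2\ne1$.

Let $R_L$ be the universal ring, over $k$, for the deformations of $E[p]\otimes k|_{G_L}$ which
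\begin{itemize}
\item have cyclotomic determinant and are unramified outside $pN$ and $\CQ$;
\item are unipotent on inertia at the primes dividing $N$;
\item have at $\fp$ a free quotient of rank one, with character $\psi_\fp$ lifting $\lambda$.
\end{itemize}
At $w\mid r\in\CQ$ the universal deformation is a sum of two characters \cite[\S2.8]{DDT}. Let $\psi_w$ be the one belonging to $\alpha_r$. The group $\Gamma$ acts $k$-linearly on $R_F$, and restriction to $G_F$ gives a $\Gamma$-invariant map $b:R_F\to R_\BQ$.

\begin{lem}\label{lem:free}
One can choose $\CQ$ so that, with $m=1+\#\CQ_1$, the cotangent space of $R_\BQ$ has dimension $m$, that of $R_F$ is free of rank $m$ over $k[\Gamma]$, and $b$ is surjective.
\end{lem}
\begin{proof}
The tangent space $\mathcal V_L$ of $R_L$ consists of the classes in $H^1(L,\ad\otimes k)$ which are unramified outside $p$ and $\CQ$, and vanish in $H^1(L_\fp,\ad/\fb)\otimes k$. The dual Selmer group $\mathcal V_L^*$ consists of the classes in $H^1(L,\ad(1)\otimes k)$ which are unramified outside $p$, trivial above $\CQ$, and vanish in $H^1(L_\fp,(\ad/\fn)(1))\otimes k$.

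The modules $\ad$ and $\ad(1)$ have no $G_F$-invariants. Also $F/\BQ$ is unramified outside $p$ and split at $\CQ$. So inflation-restriction and \eqref{eq:h0} give
$$\mathcal V_F^\Gamma=\mathcal V_\BQ,\qquad(\mathcal V_F^*)^\Gamma=\mathcal V^*_\BQ.$$
By the argument of Taylor and Wiles \cite[proof of Theorem 2.49]{DDT}, a nonzero class in $H^1(\BQ,\ad(1))$ is nontrivial at infinitely many primes $r\equiv1\pmod{p^{n+1}}$ with distinct Frobenius eigenvalues. Thus we can arrange $\mathcal V_\BQ^*=0$. Then $\mathcal V_F^*=0$, as $\Gamma$ is a $p$-group.

Now apply the Greenberg--Wiles formula \cite[\S2.3]{DDT}. Each real place contributes $-1$ and each prime above $\CQ_1$ contributes $1$. The prime $\fp$ contributes $h^1(\fb)-h^0(\fb)=2[L:\BQ]$, by \eqref{eq:h0} and local duality. The other primes contribute $0$. Hence $\dim\mathcal V_L=m[L:\BQ]$.

A $k[\Gamma]$-module whose invariants have dimension $m$ embeds in $k[\Gamma]^m$. Comparing dimensions, $\mathcal V_F$ is free. Finally $b$ is surjective because $\mathcal V_\BQ\to\mathcal V_F$ is injective.
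\end{proof}

Fix such a set $\CQ$. The lemma provides a $\Gamma$-equivariant surjection
$$\Lambda_F=k[[X_{i,\gamma}:1\le i\le m,\ \gamma\in\Gamma]]\longrightarrow R_F,\qquad\sigma X_{i,\gamma}=X_{i,\sigma\gamma}.$$
It induces a surjection $\Lambda_\BQ=k[[X_1,\dots,X_m]]\to R_\BQ$, compatible with the map $b:\Lambda_F\to\Lambda_\BQ$, $X_{i,\gamma}\mapsto X_i$.

\subsection{Hecke Modules}
The group $1+\fp\subset F_\fp^\times$ is torsion free. By the normal basis theorem it contains an element $u$ which generates a free $\BZ_p[\Gamma]$-submodule of finite index. Let $W\subset\CO_\fp^\times$ be the closed subgroup generated by $\mu_{p-1}$ and the conjugates of $u^p$. Then $W\cap\BZ_p^\times=W^\Gamma$ is generated by $\mu_{p-1}$ and $\Nm(u)^p$. So $\Delta_p=\BZ_p^\times/W^\Gamma$ is a nontrivial cyclic $p$-group.

Choose $\nu\ge2$ with $1+p^{\nu-1}\CO_\fp\subset W$. For $0\ne a\in\CO_\fp$ put
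$$J(a)=\left\{\smat xyz1:\ y\in\fp^{-c},\ z\in p^\nu\CO_\fp,\ x-yz\in aW\right\}\subset\PGL_2(F_\fp).$$
Then $J=J(1)$ is a $\Gamma$-stable open subgroup. The identity $\smat xyz1=\smat1y01\smat{x-yz}001\smat10z1$ shows that $J(a)=J\,\diag(a,1)J$. Put $J_\BQ=J\cap\PGL_2(\BQ_p)$. Since $c<e$, we have $\fp^{-c}\cap\BQ_p=\BZ_p$, and hence
\begin{equation}\label{eq:coset}
J(a)\cap\PGL_2(\BQ_p)=J_\BQ\,\diag(a,1)\,J_\BQ\qquad(0\ne a\in\BZ_p).
\end{equation}

For $r\in\CQ$ let $\Delta_r$ be the largest $p$-quotient of $\BF_r^\times$. Define $U_F$ by changing $U_F^0$ at $\fp$ and above $\CQ$. At $\fp$ take $J$. At $w\mid r\in\CQ$ take the elements of the standard Iwahori subgroup $I_w$ whose two diagonal entries have the same image in $\Delta_r$. Put $U_\BQ=U_F\cap G(\BA_\BQ)$.

Let $\CH_L$ be the commutative $\BF_p$-algebra on the following symbols:
\begin{itemize}
\item $T_w$, for $w$ above a prime $r\notin\CQ$, $r\nmid pN$, which splits completely in $F$;
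\item $[a]_w$, multiplicative in $0\ne a\in\CO_w$, for $w$ above $\CQ\cup\{p\}$.
\end{itemize}
It acts on functions on $X(U_L)$, with $[a]_w$ acting as the double coset of $\diag(a,1)$. By duality it acts on $\BF_p[X(U_L)]$. The group $\Gamma$ acts on $\CH_F$. Define $b:\CH_F\to\CH_\BQ$ by $T_w\mapsto T_r$ and $[a]_w\mapsto[\Nm_{F_w/\BQ_r}a]_r$ for $w\mid r$.

There is a map $\CH_L\to R_L$ which sends $T_w$ to the trace of Frobenius and $[a]_w$ to $\psi_w(a)$, through local class field theory. It commutes with $b$ and with $\Gamma$. Its image is dense, because $R_L$ is generated by traces and the primes used have density one in $F$ (for $L=\BQ$ use the surjectivity of $b$). Let $\fm$ be the inverse image of the maximal ideal. Put
$$M_L=\BF_p[X(U_L)]_\fm.$$
Let $\BT_L$ be the reduction modulo $p$ of the $\BZ_p$-algebra generated by the same operators on $\BZ_p[X(U_L)]_\fm$.

For $w\mid r\in\CQ$, replace a function $\theta(x)$ by $\theta(x)-\alpha_r^{-1}\theta(x\,\diag(r^{-1},1)_w)$. Doing this to $\theta_L$ at all such $w$ gives a $k$-valued eigenfunction $\theta_L^\sharp$, which defines a functional on $M_L/\fm M_L$. The Hecke relation at $w$ gives
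\begin{equation}\label{eq:trace}
\sum_{g\in\prod_{w\mid\CQ}\PGL_2(\CO_w)/I_w}\theta^\sharp_L(xg)=\iota^{[L:\BQ]}\theta_L(x),\qquad\iota=\prod_{r\in\CQ}r(1-\alpha_r^{-2})\ne0.
\end{equation}
In particular $\theta_L^\sharp\ne0$ and $M_L\ne0$.

\begin{lem}\label{lem:hecke}
We have $\dim M_L=\dim\BT_L$, and $\CH_L\to\BT_L$ factors through a surjection $R_L\to\BT_L$.
\end{lem}
\begin{proof}
Let $\Pi$ be an automorphic representation contributing to $\BZ_p[X(U_L)]_\fm$. It is not one-dimensional, by \eqref{eq:noneis}. So it has a Galois representation, compatible with the local Langlands correspondence away from $p$ \cite{Ca2,Tay}, and this representation lifts $E[p]$.

Since $E[p]$ is ramified at $w\mid N$, the representation $\Pi$ is new at $w$. At $w\mid\CQ$, the eigenvalues of $[r]_w$ are Frobenius eigenvalues, and only one of these reduces to $\alpha_r$. At $\fp$, the part of $\Pi_\fp^J$ on which $[\pi]_\fp$ is invertible embeds in the Jacquet module. If that module has dimension two, the two eigenvalues have product $p$, so at most one is a unit. Thus $\Pi$ contributes at most a line for each embedding of $k$. Different $\Pi$ have different eigenvalues, by the Chebotarev theorem. (For $L=\BQ$, two of them which agree on $G_F$ differ by a character of $\Gamma$, which is trivial since the determinant is fixed.) So the Hecke algebra over $\BZ_p$ is reduced and has the same rank as its module.

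By \cite{Ca3} the Galois representations come from one with coefficients in this algebra. It satisfies our local conditions, with $\psi_w(a)=[a]_w$. At $\fp$ this is the theorem of Wiles and Hida on nearly ordinary forms \cite{Hi}. Elsewhere it is local-global compatibility.
\end{proof}

We now write down $m$ relations. Let $Y_1\in\Lambda_F$ lift $[u]_\fp-1$, and put $Z_1=Y_1^p$. Number the primes in $\CQ_1$ as $r_2,\dots,r_m$. For each $i\ge2$ choose $w\mid r_i$ and a unit $a$ generating $\Delta_{r_i}$. Let $Y_i$ lift $[a]_w-1$, and put $Z_i=Y_i^{\#\Delta_{r_i}}$. All the elements $\sigma Z_i$, $\sigma\in\Gamma$, vanish in $\BT_F$.

\begin{lem}\label{lem:Q}
The module $M_\BQ$ is free of rank one over $\BT_\BQ$, and $\BT_\BQ=\Lambda_\BQ/(bZ_1,\dots,bZ_m)$.
\end{lem}
\begin{proof}
We use the following theorem \cite[Theorem 1.1]{Br}. Let $A\to A'$ be a local map of Artin local rings, where the embedding dimension of $A'$ is at most that of $A$. Suppose that a nonzero finite $A'$-module is flat over $A$. Then it is free over $A'$, the ring $A'$ is flat over $A$, and $A'/\fm_AA'$ is a complete intersection.

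Let $\Delta=\Delta_p\times\prod_{r\in\CQ_1}\Delta_r$. It acts on $X(U_\BQ)$ through the operators $[a]$ with $a$ a unit, and the action is free. Indeed $G(\BQ)$ has elements of order $p$ only if $p=3$. Such an element generates $\BQ(\sqrt{-3})$, in which $r_0$ is inert, so it lies in no Iwahori subgroup at $r_0$.

Hence $M_\BQ$ is free over $A=k[\Delta]$, which has embedding dimension $m$. The theorem applies with $A'=\BT_\BQ$. The rank is one by Lemma \ref{lem:hecke}.

Write $A=k[[t_1,\dots,t_m]]/(z_1,\dots,z_m)$, where $1+t_i$ is a generator of the $i$-th factor of $\Delta$, chosen as above for $i\geq 2$. Here $z_1=([\Nm u]-1)^p$, and $z_i=t_i^{\#\Delta_{r_i}}$ for $i\ge2$. Choose lifts $\tilde t_i\in\Lambda_\BQ$ of the images of the $t_i$, with $\tilde t_i=bY_i$ for $i\ge2$.

Since $\BT_\BQ$ is flat over $A$ with complete intersection fibre, the kernel of $A[[X_1,\dots,X_m]]\to\BT_\BQ$ is generated by $m$ elements. It contains the $m$ elements $t_i-\tilde t_i$, which are independent in the cotangent space. So they generate it. Therefore the kernel $I$ of $\Lambda_\BQ\to\BT_\BQ$ is generated by the $z_i(\tilde t)$. We have $z_i(\tilde t)=bZ_i$ for $i\ge2$, and $z_1(\tilde t)-bZ_1$ is the $p$-th power of an element of $I$. Nakayama's lemma finishes the proof.
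\end{proof}

\subsection{The Norm Congruence}
Fix $\xi=\sum n_x[x]\in\BZ[G(\BA_\BQ)]$ and $y\in G(\BA_\BQ)$. Let $\xi_L$ be the projection of $\xi$ to $M_L$. Let $\varepsilon_{y,L}$ be the function $x\mapsto\#(G(L)\cap xU_Ly^{-1})$ on $X(U_L)$. For $s\in\Lambda_L$ put
$$\ell_L(s)=\varepsilon_{y,L}(s\,\xi_L)\in\BF_p.$$
The map $\ell_F$ is additive and $\Gamma$-invariant, because $\xi$, $y$ and $\fm$ are fixed by $\Gamma$. Write $\Nm s=\prod_{\gamma\in\Gamma}\gamma s$.

\begin{lem}\label{lem:norm}
For all $s\in\Lambda_F$ we have $\ell_F(\Nm s)=\ell_\BQ(bs)$.
\end{lem}
\begin{proof}
View $h\in\CH_L$ as an $\BF_p$-valued function on $G(\BA_L)$. Then $(h\varepsilon_{y,L})(x)=\sum_{\beta\in G(L)}h(x^{-1}\beta y)$. We claim that for $h\in\CH_F$ and $x\in G(\BA_\BQ)$,
\begin{equation}\label{eq:brauer}
\sum_{\beta\in G(F)}(\Nm h)(x^{-1}\beta y)=\sum_{\beta\in G(\BQ)}(bh)(x^{-1}\beta y).
\end{equation}
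Write $h=\sum_{i}h_i$ as a sum of monomials, and expand $\Nm h$ as a sum over maps from $\Gamma$ to the index set. The group $\Gamma$ permutes these maps, and the terms of one orbit contribute equally to the left side. Only the constant maps survive modulo $p$. So we may assume that $h$ is a monomial.

Next, $\Gamma$ permutes the $\beta$, and only those in $G(\BQ)$ survive. It remains to see that $\Nm h$ restricts to $bh$ on $G(\BA_\BQ)$, which we check at each prime. At $p$ it is \eqref{eq:coset}. At a completely split prime, $\Nm h$ is the tensor product of $e$ copies of the local factor of $bh$. Its restriction to the diagonal is the $e$-th power of an $\BF_p$-valued function, which is that function. At the other primes both are characteristic functions of the level groups. This proves \eqref{eq:brauer}.

The algebra $\CH_\BQ$ is generated over $b(\CH_F)$ by the $[a]_p$ with $a\in\BZ_p^\times$, and these act through the $p$-group $\Delta_p$. So $M_\BQ$ is also the localization of $\BF_p[X(U_\BQ)]$ as an $\CH_F$-module. Since $\CH_F$ is dense in $R_F$, there is $h\in\CH_F$ which acts as $s$ on $M_F$, as $bs$ on $M_\BQ$, and as zero on all other localizations of $\BF_p[X(U_F)]$ and $\BF_p[X(U_\BQ)]$. Apply \eqref{eq:brauer} to this $h$.
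\end{proof}

\begin{prop}\label{prop:gen}
If $\xi_\BQ$ generates $M_\BQ$ over $\BT_\BQ$, then $\xi_F$ generates $M_F$ over $\BT_F$.
\end{prop}
\begin{proof}
We use Wiebe's theorem \cite[Theorem 2.3.16]{BH}. An Artin local ring is a complete intersection if and only if the Fitting ideal of its maximal ideal is nonzero, and then this ideal is the socle. For a ring $k[[X_1,\dots,X_m]]/(\sum_jc_{ij}X_j)_{1\le i\le m}$ of finite length, the socle is spanned by $\det(c_{ij})$.

Write $Z_i=\sum_{j,\gamma}c_{i,j,\gamma}X_{j,\gamma}$ in $\Lambda_F$. Then
$$\sigma Z_i=\sum_{j,\gamma}\sigma(c_{i,j,\gamma})X_{j,\sigma\gamma},\qquad bZ_i=\sum_j\Big(\sum_\gamma bc_{i,j,\gamma}\Big)X_j.$$
Let $\delta_F$ and $\delta_\BQ$ be the determinants of these two systems, of sizes $me$ and $m$. By Lemma \ref{lem:Q}, $\delta_\BQ$ spans the socle of $\BT_\BQ$, and $\delta_\BQ\xi_\BQ\ne0$. The stabilizers in $X(U_\BQ)$ have order prime to $p$, as seen in the proof of that lemma. So we can choose $y$ with $\ell_\BQ(\delta_\BQ)\ne0$.

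Expand $\delta_F$ as a sum over the permutations of $\{1,\dots,m\}\times\Gamma$. The group $\Gamma$ acts on these by conjugation, and conjugate permutations give conjugate terms. So only the permutations commuting with $\Gamma$ contribute to $\ell_F(\delta_F)$. They are the maps $(i,\sigma)\mapsto(\tau i,\sigma\gamma_i)$, with $\tau\in S_m$ and $\gamma_i\in\Gamma$. As $e$ is odd, such a map has the same sign as $\tau$. By Lemma \ref{lem:norm},
$$\ell_F(\delta_F)=\sum_{\tau,(\gamma_i)}\mathrm{sgn}(\tau)\,\ell_F\Big(\Nm\prod_ic_{i,\tau i,\gamma_i}\Big)=\sum_{\tau,(\gamma_i)}\mathrm{sgn}(\tau)\,\ell_\BQ\Big(\prod_ibc_{i,\tau i,\gamma_i}\Big)=\ell_\BQ(\delta_\BQ)\ne0.$$

Thus $\delta_F\xi_F\ne0$. The image of $\delta_F$ lies in the Fitting ideal of the maximal ideal of $\BT_F$. So it spans the socle of $\BT_F$, and lies in every nonzero ideal. Hence the annihilator of $\xi_F$ is zero. Since $\dim\BT_F=\dim M_F$, we get $M_F=\BT_F\xi_F$.
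\end{proof}

\begin{proof}[The Proof of Theorem \ref{th:bc}]
Let $\xi^0\in\BZ[G(\BA_\BQ)]$ satisfy $\theta_\BQ(\xi^0)\ne0$. Put $\xi=\sum_g\xi^0g$, where $g$ runs over representatives of $\prod_{r\in\CQ}\PGL_2(\BZ_r)/I_r$. These cosets are the $\Gamma$-fixed points of the index set in \eqref{eq:trace} for $L=F$. As $\theta_F^\sharp$ is $\Gamma$-invariant, we obtain
$$\theta^\sharp_\BQ(\xi)=\iota\,\theta_\BQ(\xi^0),\qquad\theta_F^\sharp(\xi)=\iota^e\,\theta_F(\xi^0).$$
By the first equality and Lemma \ref{lem:Q}, $\xi_\BQ$ generates $M_\BQ$. So $\xi_F$ generates $M_F$, and the nonzero eigenfunctional $\theta_F^\sharp$ does not vanish on it. Hence $\theta_F(\xi^0)\ne0$.

The kernel of $\theta_F$ on $\BF_p[G(\BA_\BQ)]$ is therefore contained in that of the nonzero functional $\theta_\BQ$. So the two are proportional, with nonzero ratio.
\end{proof}

\subsection{Gross Points in the Tower}

\begin{thm}\label{th:unit}
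$P_F(1)$ is a $p$-adic unit.
\end{thm}
\begin{proof}
Choose a large prime $r$ which is inert in $K$, splits completely in $F$, and has $p\nmid a_r$. Then $T(F)\cap V_r=1$, and $P_L(r)=a_r^{[L:\BQ]}P_L(1)$ is an integer for $L=\BQ,F$. Let $x\in G(\BQ_r)$ be the component at $r$ of a Gross point of conductor $r$ over $\BQ$. It also serves for $F$.

Take $c=0$, $e-1$ or $(e-1)/2$, according as $p$ is split, inert or ramified in $K$. In the inert case $T(F_\fp)$ fixes $v_{-e}$. In the ramified case it preserves the middle edge $\{v_{-c},v_{-c-1}\}$ of the path from $v_0$ to $v_{-e}$. Let $\fc=r\fp$ in the inert case and $\fc=r$ otherwise. Write $V_L$ and $C_L$ for $V_\fc$ and $C_\fc$ over $L$, and $\theta_F=\theta_{F,c}$. By Lemma \ref{lem:euler},
\begin{equation}\label{eq:stab}
\sum_{t\in C_L}\theta_L(tx)=\begin{cases}(\alpha-\alpha^{-1})P_L(r)&\text{if $p$ is inert},\\(1-\alpha^{-1})P_L(r)&\text{otherwise}.\end{cases}
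\end{equation}
The factors are nonzero by (ii). So the sum is nonzero for $L=\BQ$, by Lemma \ref{lem:base}. We must show that it is nonzero for $L=F$, and there only the classes $t\in C_F^\Gamma$ contribute.

Put $Y_L=T(\BA_L)/V_L$, so that $1\to T(L)\to Y_L\to C_L\to1$ is exact. The $p$-group $H^1(\Gamma,T(F))$ embeds in $H^1(\BQ,T)$, which is killed by $2$. Hence it is trivial, and $C_F^\Gamma=Y_F^\Gamma/T(\BQ)$.

Compare $Y_\BQ$ with $Y_F^\Gamma$ prime by prime. They agree at $r$, which splits completely. At a prime $w\nmid pr$ the local factor is $\BZ$, $0$ or $\BZ/2\BZ$, and it is unchanged by an unramified extension of odd degree. If $p$ is inert or ramified in $K$, the factor at $p$ has order $p+1$ or $2$ for both fields, and again they agree. In these two cases $C_F^\Gamma=C_\BQ$, and Theorem \ref{th:bc} concludes the proof.

Suppose that $p$ splits. The factor at $p$ is then $d^\BZ$ for $F$ and $d^{e\BZ}$ for $\BQ$. So $C_F^\Gamma$ is the disjoint union of the cosets $d^{-i}C_\BQ$, $0\le i<e$. Since $\theta_{F,0}(d^{-i}tx)=\theta_{F,i}(tx)$, the sum \eqref{eq:stab} for $F$ is $\sum_i\kappa_i$ times the sum for $\BQ$.

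Let $g_i$ be the restriction of $f_F(\,\cdot\,d^{-i})\bmod p$ to $G(\BA_\BQ)$. Let $\theta'$ be the right translate of $\theta_\BQ$ by $\smat01p0$. This matrix reverses the path $v_0,\dots,v_{-e}$. So Theorem \ref{th:bc} gives
$$g_i-\alpha^{-1}g_{i+1}=\kappa_i\theta_\BQ,\qquad g_{i+1}-\alpha^{-1}g_i=\kappa_{e-1-i}\theta'.$$
Modulo $\BF_p\theta'$ we get $g_{i+1}\equiv\alpha^{-1}g_i$, and so $\kappa_{i+1}\theta_\BQ\equiv\alpha^{-1}\kappa_i\theta_\BQ$. Here $\alpha^2\ne1$ by (ii), so $\theta_\BQ$ and $\theta'$ are independent by Lemma \ref{lem:ihara}. Thus $\kappa_i=\alpha^{-i}\kappa_0$. As $\alpha^e=\alpha$, we find $\sum_i\kappa_i=\kappa_0\ne0$.
\end{proof}

\section{\bf Ring Class Twists of $E$}

Keep $F=F_n$, and let $\chi$ be an admissible character of $K_n$. Let $\fc'$ be the product of the primes of $F$ above $S$ at which $\chi$ ramifies. Put $\fc=\fp^j\fc'$, with $j\ge2$ so large that $T(F)\cap V_\fc=1$ and $\chi$ is trivial on the component of $V_\fc$ at $\fp$. Away from $p$, the character $\chi$ is tamely ramified.

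\begin{lem}\label{lem:c}
$P_F(\fc)=\sum_{t\in C_\fc}f_F(tx_\fc)$ is prime to $p$.
\end{lem}
\begin{proof}
Let $w\mid\fc'$. As $\chi$ ramifies at $w$, we have $\Nm w\equiv\eta_w\pmod p$. So the number of points of $E$ over a residue field of $K_n$ above $w$ is congruent to $2-a_w$ if $w$ splits, and to $-a_w^2$ if $w$ is inert. This number is prime to $p$, by the definition of $S$ and because $K_n/K$ is a $p$-extension. Thus $p\nmid a_w-1-\eta_w$. Now use Lemma \ref{lem:euler} and Theorem \ref{th:unit}.
\end{proof}

\subsection{Rank Zero Twists}

\begin{prop}\label{prop:zero}
If $r(\chi)=0$, then $L(1,E,\chi)\ne0$, and the $\chi$-parts of $E(H_\chi)$ and $\Sha(E/H_\chi)$ are finite.
\end{prop}
\begin{proof}
The character $\chi$ factors through $C_\fc$. Modulo the prime of $\BZ[\chi]$ above $p$, the sum $\sum_tf_F(tx_\fc)\chi(t)$ is congruent to $P_F(\fc)$. So it is nonzero, and Theorem \ref{th:wald} applies.
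\end{proof}

\subsection{Heegner Points and the Gross--Zagier Formula}
Let $\fq\mid N^-$ be a prime of $F$. Let $B'$ be the quaternion algebra over $F$ whose invariants differ from those of $B_F$ exactly at $\fq$ and at one real place. Embed $K_n$ in $B'$, and identify $B'_\fq$ with $M_2(F_\fq)$ so that $\CO_{K_n}\subset M_2(\CO_\fq)$. Identify the finite adeles of $B'$ and $B_F$ away from $\fq$, compatibly with $K_n$.

Let $U'$ be a sufficiently small open normal subgroup of the prime-to-$\fq$ part of $(\wh\CR\otimes\CO_F)^\times$. Let $\mathcal X_0$ and $\mathcal X$ be the complete Shimura curves over $F$ of level $U'$ away from $\fq$, with maximal and Iwahori level at $\fq$ respectively. Let $z$ be the point of the upper half plane fixed by $K_n^\times$. We use the following description of the reduction over $\CO_\fq^{\rm ur}$; see \cite{Ca1,Ja,CV}, and \cite{DR} if $B'=M_2(\BQ)$.
\begin{itemize}
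\item $\mathcal X_0$ has a smooth model. Its supersingular points form the set $\Sigma=B_F^\times\backslash\wh B_F^\times/U'\CO_{B_F,\fq}^\times$, compatibly with the Hecke action away from $\fq$.
\item The adelic identification can be chosen so that, when $g_\fq=1$, the CM point $[z,g]\in\mathcal X_0$ reduces to the class of $g$ in $\Sigma$. This point is defined over $\CO_\fq^{\rm ur}$.
\item $\mathcal X$ has a regular semistable model. Its special fibre consists of two copies of that of $\mathcal X_0$, crossing at $\Sigma$. The map $\mathcal X\to\mathcal X_0$ is an isomorphism on the first copy, and is purely inseparable of degree $\Nm\fq$ on the second.
\end{itemize}

Let $\mathcal J$ be the Jacobian of $\mathcal X$. Orient all edges of the dual graph from the second copy to the first. The character group of the toric part of $\mathcal J$ is the first homology of this graph, a subgroup of $\BZ^\Sigma$. Over $F_\fq^{\rm ur}$ the curve $E$ is a Tate curve, with character group $\BZ$. So each $\Phi\in\Hom_F(\mathcal J,E)$ gives a function $h_\Phi=\Phi^*(1):\Sigma\to\BZ$.

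\begin{lem}\label{lem:param}
There is $\Phi$ such that $h_\Phi$ is $f_F$ times an integer prime to $p$.
\end{lem}
\begin{proof}
Suppose that $\Phi$ is not divisible by $p$. Then $\mathcal J[p]\to E[p]$ is nonzero, hence surjective. By (i), some element $\sigma$ of the inertia group at $\fq$ acts nontrivially on $E[p]$. Since $(\sigma-1)\mathcal J[p]$ lies in the toric part of $\mathcal J[p]$, the map $\Phi$ is nonzero on the toric part. This means that $h_\Phi\not\equiv0\pmod p$.

In particular $\Phi\mapsto h_\Phi$ is injective. It maps $\Hom_F(\mathcal J,E)\otimes\BQ$ to the space of functions on $\Sigma$ with the Hecke eigenvalues of $E$. These two spaces have the same dimension, by Faltings' isogeny theorem and the Jacquet--Langlands correspondence. Take $\Phi$ primitive on the line corresponding to $f_F$.
\end{proof}

Fix this $\Phi$. Like $f_F$, it is invariant under the centre and under the prime-to-$\fq$ part of $(\wh\CR\otimes\CO_F)^\times$, by the injectivity just proved. Choose a prime $w$ as in \eqref{eq:noneis}, outside the level, which acts trivially on the set of geometric components of $\mathcal X$. Then $\partial=T_w-\Nm w-1$ sends points to divisors of degree zero on each component. Define the Heegner points
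$$y_t=\Phi(\partial[z,tx_\fc])\in E(H_{\fc\fq}),\qquad t\in C_{\fc\fq}.$$
By Shimura's reciprocity law they are the Galois conjugates of $y_1$.

\begin{thm}[{\cite[Theorem 1.2]{YZZ}}, {\cite[Theorem 3.2]{Ne1}}]\label{th:gz}
Let $\chi$ be a character of $C_{\fc\fq}$ such that the $\chi$-component of $y_1$ in $E(H_{\fc\fq})\otimes\BC$ is nonzero. Then $L(s,E,\chi)$ has a simple zero at $s=1$, this component spans $(E(H_\chi)\otimes\BC)^\chi$, and the $\chi$-part of $\Sha(E/H_\chi)$ is finite.
\end{thm}

\subsection{Rank One Twists}
Fix an embedding of $\overline F$ in $\overline F_\fq$. The Tate uniformization and $\ord_\fq$ give a homomorphism
$$\upsilon:E(\overline F_\fq)=\overline F_\fq^\times/q_E^\BZ\longrightarrow\BQ/\BZ\longrightarrow\BQ_p/\BZ_p.$$

\begin{lem}\label{lem:key}
There is an integer $u_0$ prime to $p$ such that $\upsilon(y_t)=\dfrac{u_0f_F(tx_\fc)}{\Nm\fq+1}$ for all $t$.
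\end{lem}
\begin{proof}
At a point of $\Sigma$ the curve $\mathcal X$ has a local equation $ab=\varpi_\fq$, where $a$ is a parameter on the first copy and $b$ on the second. A point $P$ with this reduction $\overline P$ determines the point at distance $\ord_\fq b(P)$ along the corresponding edge.

We use Raynaud's description of the specialization map to the component group (see \cite[Appendix]{BD} or \cite{BR}). For a divisor of degree zero on each component, the valuation of its image under $\Phi$ is, up to a fixed sign, the integral of $h_\Phi$ along a chain in the graph bounding the divisor. Whole edges contribute integers. So for a divisor with supersingular reduction,
$$\upsilon\Big(\Phi\Big(\sum n_PP\Big)\Big)=\pm\sum n_P\,\ord_\fq b(P)\;h_\Phi(\overline P).$$

Suppose that $P$ lies above an $\CO_\fq^{\rm ur}$-point of $\mathcal X_0$. A local equation of that point pulls back to $\epsilon_1a+\epsilon_2b^{\Nm\fq}$, with units $\epsilon_1,\epsilon_2$. Hence $\ord_\fq a(P)=\Nm\fq\cdot\ord_\fq b(P)$, which gives $\ord_\fq b(P)=1/(\Nm\fq+1)$.

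Since $\fq$ is inert in $K_n$, we may represent $t$ by an idele which is a unit at $\fq$. The last computation then applies to every point of $\partial[z,tx_\fc]$. The lemma follows from Lemma \ref{lem:param} and \eqref{eq:noneis}.
\end{proof}

\begin{prop}\label{prop:one}
If the admissible character $\chi$ ramifies at $\fq$, then the $\chi$-component of $y_1$ is nonzero.
\end{prop}
\begin{proof}
Let $I$ be the kernel of $C_{\fc\fq}\to C_\fc$. It is the inertia group at $\fq$, and it has order $\Nm\fq+1$ because $T(F)\cap V_\fc=1$. Let $C'=\ker\chi\subset C_{\fc\fq}$, and let $p^i>1$ be the order of $\chi(I)$. The points $\tilde y_t=\sum_{s\in tC'}y_s$ lie in $E(H_\chi)$ and are conjugate to one another.

The function $f_F(sx_\fc)$ is constant on cosets of $I$, and $\#(C'\cap I)=(\Nm\fq+1)/p^i$. So Lemma \ref{lem:key} gives
$$\upsilon(\tilde y_t)=\frac{u_0}{p^i}\sum_{s\in tC'I/I}f_F(sx_\fc).$$
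As $t$ runs over the cosets of $C'I$, the sums on the right add up to $P_F(\fc)$. By Lemma \ref{lem:c}, some $\upsilon(\tilde y_t)$ has order exactly $p^i$.

Assume that the $\chi$-component of $y_1$ vanishes. The faithful characters of the cyclic group $\Gal(H_\chi/K_n)$ are conjugate, so $\tilde y_t$ has no component at any of them. Thus $(\tau-1)\tilde y_t$ is torsion, where $\tau\in\Gal(H_\chi/K_n)$ has order $p$.

We have $E(K_n)[p]=0$ by (i), and hence $E(H_\chi)[p]=0$. So a prime-to-$p$ multiple of $\tilde y_t$ is fixed by $\tau$. But $\tau$ lies in the inertia group at $\fq$, so its fixed field has ramification index $p^{i-1}$ there. Then $p^{i-1}\upsilon(\tilde y_t)=0$, a contradiction.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{th:chi}]
Part (1), the last assertion, and the finiteness of the $\chi$-part of $\Sha$ follow from Proposition \ref{prop:zero} if $r(\chi)=0$, and from Proposition \ref{prop:one} and Theorem \ref{th:gz} if $r(\chi)=1$.

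For an abelian extension $H/K_n$, the Weil restriction of $E/H$ splits up to isogeny according to the conjugacy classes of characters of $\Gal(H/K_n)$. So $\Sha(E/H)$ is finite as soon as all these characters are admissible. This holds for $H=H_\chi$.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{th:field}]
There is at most one prime of $F_n$ above $q$. So the admissible characters of $K_n$ unramified above $N/q$ form a group. These groups are stable under $\Gal(K_n/\BQ)$ and under restriction to higher layers. Hence $H$ lies in a finite Galois extension $H'/\BQ$ which is abelian over some $K_n$, with all characters in this group. As above $\Sha(E/H')$ is finite, and so is $\Sha(E/H)$.

For (1), it suffices to show that $\ord_{s=1}L(s,E,\rho)$ equals the multiplicity of $\rho$ in $E(H')\otimes\BC$, for each irreducible representation $\rho$ of $\Gal(H'/\BQ)$. Let $\chi$ be a character of $\Gal(H'/K_n)$ occurring in $\rho$. If $\chi=1$, then $\rho$ is a Dirichlet character, and both numbers are zero by Theorem \ref{th:chi}.

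If $\chi\ne1$, complex conjugation does not fix $\chi$. So the stabilizer of $\chi$ in the cyclic group $\Gal(K_n/\BQ)$ is $\Gal(K_n/K_i)$ for some $i$. Extend $\chi$ to a character of $\Gal(H'/K_i)$, and let $\chi'$ be its minus part under complex conjugation. Then $\chi'$ is an admissible character of $K_i$ which extends $\chi$, and $r(\chi')=r(\chi)$. By Clifford theory, $\rho$ is induced from $\chi'\psi$ for a character $\psi$ of $\Gal(K_n/K_i)$. Now
$$L(s,E,\chi)=\prod_\psi L(s,E/K_i,\chi'\psi),$$
and all the factors are entire. Apply Theorem \ref{th:chi} to $\chi$ and to $\chi'$. The factor with $\psi=1$ vanishes to order $r(\chi)$, so the others do not vanish. The same count applies to the multiplicities in the Mordell--Weil group. This proves (1).

The rank formula counts the characters of $\Gal(H/K_n)$ which ramify above $q$. If $p\mid q+1$, then $p^{n+1}$ divides $\Nm\fq+1=q^{p^n}+1$. So there are such fields $H$ with $e_q\ge p^{n+1}$.
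\end{proof}

\begin{proof}[The Proof of Theorem \ref{th:eleven}]
The curve $X_0(11)$ has $\Delta_E=-11^5$, $a_3=-1$ and surjective mod $3$ representation. It is $5$-isogenous to $y^2+y=x^3-x^2$, whose $3$-division polynomial is $3x^4-4x^3+3x-1$. Putting $x=t-1$ gives $3t^4-16t^3+30t^2-21t+3$, which has roots of $3$-adic valuation $1/3$. So $E[3]$ is wildly ramified at $3$, and (i) and (ii) hold.

The Shimura set of discriminant $11$ has two points, with stabilizers of orders $2$ and $3$. The function $f_\BQ$ takes the values $2$ and $-3$ on them. The ring $\CO_K$ embeds at the second point, so $P_\BQ(1)=-1$. Thus (iii) holds by Lemma \ref{lem:base}.

The prime $11$ is a primitive root modulo $9$, so it is inert in every $K_n=\BQ(\mu_{3^{n+1}})$. The listed primes lie in $S$, since their $a_\ell$ are $-2,1,-2,4,-2,0,-1$. The Kummer character of a real element is inverted by complex conjugation and has odd order, so it is a ring class character. It is admissible if the element is a unit outside $S\cup\{3,11\}$. Finally, the displayed field has degree $3^{n(k+1)}$ over $\BQ(\mu_{3^n})$ and ramification index $3^n$ at $11$. Apply Theorem \ref{th:field}.
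\end{proof}

\begin{example}
Let $E=X_0(19)$, $K=\BQ(\sqrt{-7})$ and $p=5$. Here $\Delta_E=-19^3$, $a_5=3$, and the mod $5$ representation is surjective. The function $f_\BQ$ takes the values $1$ and $-2$, and $K$ has class number one. So $(*)$ holds. The prime $q=19$ is inert in every $K_n$, and $5\mid q+1$. Theorem \ref{th:field} applies, and the rank is unbounded in $\Omega$.
\end{example}

\end{document}
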